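\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\title{Measurable cocycle superrigidity for the Bernoulli shift over a free Burnside group.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\genset}{\mathcal{S}}
\newcommand{\tM}{\widetilde{M}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\maketitle

\begin{abstract}
Popa showed that, over a Bernoulli shift of a Kazhdan group or of a nonamenable product of infinite groups, every measurable cocycle with countable target is cohomologous to a homomorphism. We prove the same for free Burnside groups of large odd exponent, which have finite centralizers and need not be Kazhdan. It follows that their Bernoulli shifts are orbit equivalence superrigid. We also show that the associated II$_1$ factors remember the rank and the exponent.
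\end{abstract}

\section{Introduction.}
\label{section:intro}

Let $G$ be a countably infinite group and let $A$ be a standard probability space which is not a single atom. The Bernoulli shift $A^G$ carries the product measure and the action $(gx)(h)=x(g^{-1}h)$. Theorems of Popa \cite{popa07,popa08} show that if $G$ has property (T), or is the product of a nonamenable group and an infinite group, then $G$ has the following property.

\begin{definition}
Suppose that $G$ acts on a probability space $X$, preserving the measure, and that $H$ is a countable group. A cocycle is a measurable map $c:G\times X\to H$ satisfying $c(gh,x)=c(g,hx)c(h,x)$ almost everywhere. Cocycles $c$ and $c'$ are cohomologous if $c(g,x)=b(gx)c'(g,x)b(x)^{-1}$ almost everywhere for some measurable $b:X\to H$. We say that $G$ has Bernoulli cocycle rigidity if, for all $A$ and all countable $H$, every cocycle $G\times A^G\to H$ is cohomologous to a homomorphism $G\to H$.
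\end{definition}

Determining which groups have this property is Problem IV of Ioana's survey \cite{ioana18}. Popa's theorems have been extended to groups with $L^2$-rigid von Neumann algebra \cite{ps}, to nonamenable inner amenable groups \cite{td}, to nonamenable lattices in products of noncompact groups \cite{btd}, and to nonamenable exact groups which are not properly proximal \cite{ding}. If circle valued cocycles are also allowed, then the first $\ell^2$-Betti number of $G$ must vanish \cite{ps}, and it has been asked whether this suffices for nonamenable $G$ (see \cite{btd}).

We settle the problem for the free Burnside groups $B(m,n)$ of large odd exponent. Here $B(m,n)$ is the quotient of the free group of rank $m$ by the subgroup generated by all $n$th powers. These groups are nonamenable \cite{adian82}. Their first $\ell^2$-Betti numbers vanish, by work of Feldkamp and Kionke \cite{fk} for prime $n$ and of Donoso-Echenique and Silva \cite{ds} in general. To our knowledge, however, none of the results above is known to apply to them. In particular, their nontrivial elements have finite centralizers, and Osajda \cite{osajda} showed that for many $n$ they lack property (T). The closest known statement is topological: Cohen \cite{cohen}, extending work of Chung and Jiang \cite{cj} to torsion groups, untwisted all \emph{continuous} cocycles over the full shift of a one ended group.

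Call a pair of integers $(m,n)$ \emph{admissible} if $n\geq 665$ is odd and either $m\geq 3$, or $m=2$ and $n$ is large enough for Sonkin's theorem \cite{sonkin}, recalled in \S\ref{section:geometry}, to apply.

\begin{theorem}
\label{theorem:mainintro}
If $(m,n)$ is admissible, then $B(m,n)$ has Bernoulli cocycle rigidity. Moreover, if $n$ is any exponent for which $B(\infty,n)$ is nonamenable, then $B(m,n)$ has Bernoulli cocycle rigidity for all sufficiently large $m$.
\end{theorem}

Two actions are called conjugate if they are identified by an isomorphism of groups together with an isomorphism of probability spaces.

\begin{theorem}
\label{theorem:oe}
Let $(m,n)$ be admissible. Any essentially free, probability measure preserving action of a countable group which is orbit equivalent to a Bernoulli shift of $B(m,n)$ is conjugate to it.
\end{theorem}

\begin{theorem}
\label{theorem:factors}
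Let $G=B(m,n)$ with $(m,n)$ admissible, let $G'$ be a countably infinite group whose nontrivial conjugacy classes are infinite, and let $X$ and $X'$ be Bernoulli shifts of $G$ and $G'$. If $L^\infty(X)\rtimes G\cong L^\infty(X')\rtimes G'$, then the two actions are conjugate.
\end{theorem}

The abelianization of $B(m,n)$ is $(\ZZ/n\ZZ)^m$. Hence Bernoulli shifts belonging to different admissible pairs are never orbit equivalent, and the factors $L(\ZZ/2\ZZ\wr B(m,n))$ are pairwise nonisomorphic. The corresponding statement for continuous orbit equivalence is discussed in \cite{ds}. We do not treat Popa's larger class $\mathcal{U}_{\mathrm{fin}}$ of target groups, and we do not know whether the action of $G'$ in Theorem \ref{theorem:factors} may be taken arbitrary.

\subsection{Outline}
In \S\ref{section:geometry} we study the random polygon in the Cayley graph of $B(r,n)$ which spells the relation $(s_1s_2s_3)^n=1$, and show that for large $r$ its nonadjacent edges are far apart in a spectral sense (Lemma \ref{lemma:polygon}). In \S\ref{section:cocycles} we deduce that two cocycles which usually agree on the generators are cohomologous (Proposition \ref{proposition:local}). Theorems \ref{theorem:mainintro} and \ref{theorem:oe} are proved in \S\ref{section:main}, and Theorem \ref{theorem:factors} in \S\ref{section:factors}.

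\paragraph{Proof strategy.} Our starting point is the detour argument of \cite{cohen}. There, a cocycle is evaluated along a path at two configurations which differ only inside a ball, and one endedness allows the path to be rerouted so that the difference is never seen. For a measurable cocycle, the difference is seen on an infinite, sparse, random set of edges, and one endedness gives no way around it. We take our detours from the Burnside relations instead.
\begin{itemize}
\item Given two cocycles, call an edge of the Cayley graph broken if they disagree on it. A closed path cannot contain exactly one broken edge.
\item Show that when broken edges are sparse, the far side of a random polygon through a broken edge usually avoids them. Thus most broken edges meet a vertex where many edges are broken, and most neighbors of such a vertex are joined by unbroken detours.
\item Change one cocycle at these vertices, halving the density of broken edges, and iterate.
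\item Following Popa, resample a configuration in small steps until it is independent of the original, and untwist.
\item Pass from large rank to small rank by means of a normal subgroup.
\end{itemize}
The use of the regular representation to control a Bernoulli shift comes from Popa's spectral gap argument \cite{popa08}, and the computation in \S\ref{section:factors} is in the spirit of \.Zuk's criterion \cite{zuk}. Small spectral radii in Burnside groups were used for a different purpose by Olshanskii and Osin \cite{oo}.

\section{Geometry of Burnside groups.}
\label{section:geometry}

\paragraph{Notation and standing assumption.} A group has exponent $n$ if it satisfies the law $g^n=1$. We write $a_1,a_2,\ldots$ for the standard generators of a free Burnside group of exponent $n$; any map from these to a group of exponent $n$ extends to a homomorphism. From now on, $n$ is fixed and $B(\infty,n)$ is assumed nonamenable. In particular $n\geq 3$. By Adian's theorem \cite{adian82}, the assumption holds for all odd $n\geq 665$.

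Let $\lambda$ denote the left regular representation of whichever group is under discussion. Random group elements will always take finitely many values. For a random element $h$ and a homomorphism $\psi$ we have
\begin{equation}
\label{equation:monotone}
\|\EE\lambda(h)\|\leq\|\EE\lambda(\psi(h))\|.
\end{equation}
Indeed, if $\mu$ and $\check\mu$ are the laws of $h$ and $h^{-1}$, then $\|\EE\lambda(h)\|^2=\lim_t\big((\check\mu*\mu)^{*t}(1)\big)^{1/t}$, and applying $\psi$ can only increase these return probabilities. We will also use Kesten's theorem \cite{kesten}: if $\mu$ is symmetric and its support generates a nonamenable group, then $\|\EE\lambda(h)\|<1$.

For a group $K$, let $P_k(K)$ be the normal subgroup generated by all $k$th powers.

\begin{lemma}
\label{lemma:powers}
If $0<k<n$, then $P_k(B(\infty,n))$ is nonamenable.
\end{lemma}

\begin{proof}
Put $F=B(\infty,n)$, and let $e$ be the least positive divisor of $n$ for which $P_e(F)$ is amenable. As $P_k(F)=P_{\gcd(k,n)}(F)$, it suffices to show that $e=n$. Suppose instead that some prime $p$ divides $n/e$. The group $Q=F/P_e(F)$ is nonamenable and has exponent $e$. The wreath product $W=Q\wr\ZZ/p\ZZ$ has exponent $ep$, so it is a quotient of $F$, and therefore $P_e(W)$ is amenable. Let $t$ generate $\ZZ/p\ZZ$, and identify $Q$ with the first factor of the base of $W$.

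If $p\nmid e$, then $P_e(W)$ contains $t$, and hence contains $qtq^{-1}t^{-1}=(q,q^{-1},1,\ldots,1)$ for all $q\in Q$. These elements generate a group which surjects onto $Q$, a contradiction. If $p\mid e$, then the identity $(qt)^p=(q,\ldots,q)$ shows that $P_e(W)$ contains a copy of $P_{e/p}(Q)=P_{e/p}(F)/P_e(F)$. Then $P_{e/p}(F)$ is amenable, contradicting the choice of $e$.
\end{proof}

\begin{lemma}
\label{lemma:norm}
Let $\rho(r):=\max_{0<k<n}\big\|\frac1r\sum_{i=1}^r\lambda(a_i^k)\big\|$, computed in $B(r,n)$. Then $\rho(r)\to 0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Fix $k$, and again put $F=B(\infty,n)$. By Lemma \ref{lemma:powers}, there is a finite symmetric set $T\subseteq F$ whose $k$th powers generate a nonamenable group. By Kesten's theorem, $\kappa:=\big\|\frac1{|T|}\sum_{t\in T}\lambda(t^k)\big\|<1$. The corresponding norm for the subset $T^d$ of the direct power $F^d$ equals $\kappa^d$. Define a homomorphism $B(r,n)\to F^d$ by sending $\lfloor r/|T|^d\rfloor$ generators to each element of $T^d$ and the remaining ones to the identity. By \eqref{equation:monotone},
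$$\Big\|\frac1r\sum_{i=1}^r\lambda(a_i^k)\Big\|\leq\kappa^d+\frac{|T|^d}{r}.$$
Let $r\to\infty$, and then let $d\to\infty$.
\end{proof}

\begin{definition}
\label{definition:r}
Set $\eta:=1/(1000n^2)$. Fix any integer $r$ such that $\rho(r)+4/r\leq\eta$ and $B(r-1,n)$ is infinite. Let $\Gamma:=B(r,n)$ and $\genset:=\{a_1^{\pm1},\ldots,a_r^{\pm1}\}$.
\end{definition}

All sufficiently large $r$ are allowed, by Lemma \ref{lemma:norm} and the nonamenability of $B(\infty,n)$.

\begin{definition}
Let $s_1,s_2,s_3$ be independent uniform elements of $\genset$, and extend the sequence by $s_{j+3}:=s_j$. The random polygon is the path $\gamma(j):=s_1\cdots s_j$, where $0\leq j\leq 3n$. For $1\leq j\leq 3n$, edge $j$ of the polygon joins $\gamma(j-1)$ to $\gamma(j)$.
\end{definition}

The polygon is closed, since $\gamma(3n)=(s_1s_2s_3)^n=1=\gamma(0)$. In particular, $\gamma(3n-1)=s_3^{-1}$. The next lemma says that, even when the labels of two nonadjacent edges are known, their relative position is very spread out.

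\begin{lemma}
\label{lemma:polygon}
For each $2\leq j\leq 3n-1$ there is an index $i\in\{1,2,3\}$, with $i\not\equiv j\pmod 3$ and with $i\neq 1$ if $j\geq 3$, which has the following property. If the other two of $s_1,s_2,s_3$ are fixed arbitrarily and we average over $s_i$, then
$$\|\EE\lambda(\gamma(j-1))\|\leq\eta.$$
\end{lemma}

\begin{proof}
If $j=2$, take $i=1$ and $k=1$. Otherwise $j\in\{3k,3k+1,3k+2\}$ for some $0<k<n$; take $i=2$ in the first two cases and $i=3$ in the last. In every case, exactly $k$ of the integers $1,\ldots,j-1$ are congruent to $i$ modulo $3$.

Let $\psi$ be the endomorphism of $\Gamma$ which kills the generators appearing in the two fixed letters and fixes all other generators. Then $\psi(\gamma(j-1))=\psi(s_i)^k$. We have $\psi(s)=s$ for all but at most four of the $2r$ elements $s\in\genset$. Hence \eqref{equation:monotone} gives
$$\|\EE\lambda(\gamma(j-1))\|\leq\|\EE\lambda(\psi(s_i)^k)\|\leq\|\EE\lambda(s_i^k)\|+\frac4r\leq\rho(r)+\frac4r\leq\eta.\qedhere$$
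\end{proof}

\paragraph{Small rank.} We need three published facts about odd exponents $n\geq665$.
\begin{itemize}
\item For $m\geq 2$, the group $B(m,n)$ is infinite and its nontrivial elements have finite centralizers (Adian \cite[Chapter VI]{adian79}). Consequently its nontrivial conjugacy classes and normal subgroups are infinite.
\item $B(2,n)$ contains a copy of $B(\infty,n)$ (Shirvanyan \cite{shirvanyan}).
\item If $n$ is sufficiently large, there is such a copy $K$ with the property that every normal subgroup of $K$ is the intersection of $K$ with a normal subgroup of $B(2,n)$ (Sonkin \cite{sonkin}).
\end{itemize}

\begin{lemma}
\label{lemma:lifts}
Let $G=B(m,n)$ with $(m,n)$ admissible. There are an infinite normal subgroup $N$ of $G$ and elements $y_1,\ldots,y_r\in G$ such that $\Lambda:=\langle y_2,\ldots,y_r\rangle$ is infinite and, for every $k\in N$, the group $\Gamma_k:=\langle ky_1,y_2,\ldots,y_r\rangle$ is isomorphic to $\Gamma$.
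\end{lemma}

\begin{proof}
We first find an infinite normal subgroup $N$ and an embedding $\iota:\Gamma\to G/N$. If $m\geq3$, let $N$ be the normal closure of $a_m$; then $G/N\cong B(m-1,n)$ contains $B(2,n)$, and hence $\Gamma$. If $m=2$, take $K$ as in Sonkin's theorem, and choose $N$ so that $N\cap K$ is the kernel of the standard retraction $K\to\Gamma$, which is infinite.

Let $y_i\in G$ be a lift of $\iota(a_i)$. Since $G$ has exponent $n$, there is a surjection $\Gamma\to\Gamma_k$ taking $a_1,\ldots,a_r$ to $ky_1,y_2,\ldots,y_r$. It is injective, because its composition with $G\to G/N$ is $\iota$. It carries the infinite group $B(r-1,n)$ onto $\Lambda$.
\end{proof}

\section{Cocycles over the Bernoulli shift.}
\label{section:cocycles}

In this section, $(Z,\nu)$ is a Bernoulli shift of $\Gamma$ and $H$ is a countable group. We discard invariant null sets without comment. Recall that the representation of $\Gamma$ on $L^2(Z)\ominus\CC$ is contained in a multiple of $\lambda$.

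\begin{lemma}
\label{lemma:sparse}
Let $h$ be a random element of $\Gamma$ with $\|\EE\lambda(h)\|\leq\eta$, and let $U,V\subseteq Z$ have measure at most $\eta$. Then $\EE\,\nu(U\cap hV)\leq\eta\,(\nu(U)+\nu(V))$.
\end{lemma}

\begin{proof}
Splitting the indicator functions into their constant and mean zero parts gives
$$\EE\,\nu(U\cap hV)\leq\nu(U)\nu(V)+\eta\sqrt{\nu(U)\nu(V)}\leq2\eta\sqrt{\nu(U)\nu(V)}\leq\eta\,(\nu(U)+\nu(V)).\qedhere$$
\end{proof}

\begin{definition}
For cocycles $c,c':\Gamma\times Z\to H$, let
$$D(c,c'):=\frac1{|\genset|}\sum_{s\in\genset}\nu\{z:c(s,z)\neq c'(s,z)\}.$$
\end{definition}

The following lemma contains the detour argument.

\begin{lemma}
\label{lemma:halving}
Suppose that $D:=D(c,c')\leq\eta/(2r)$. Then there is a measurable $b:Z\to H$, equal to $1_H$ outside a set of measure at most $16D$, such that the cocycle $c''(g,z):=b(gz)c'(g,z)b(z)^{-1}$ satisfies $D(c,c'')\leq D/2$.
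\end{lemma}

\begin{proof}
Put $f_z(g):=c(g^{-1},z)^{-1}c'(g^{-1},z)$, and write $g\sim_zh$ if $f_z(g)=f_z(h)$. This is an equivalence relation on $\Gamma$. The cocycle identity gives
\begin{equation}
\label{equation:f}
f_z(gh)=c(g^{-1},z)^{-1}f_{g^{-1}z}(h)\,c'(g^{-1},z),
\end{equation}
so $gh\sim_zgh'$ if and only if $h\sim_{g^{-1}z}h'$.

\paragraph{Broken edges and bad vertices.} For $s\in\genset$, let $U_s:=\{z:1\not\sim_zs\}$. This is the set where $c(s^{-1},\cdot)$ and $c'(s^{-1},\cdot)$ differ, so the average of $\nu(U_s)$ over $\genset$ is $D$. Call the edge from $g$ to $gs$ \emph{broken} if $g\not\sim_zgs$, that is, if $z\in gU_s$. Let $V$ be the set of $z$ which lie in $U_s$ for more than $|\genset|/16$ values of $s$. Call a vertex $g$ \emph{bad} if $z\in gV$, and \emph{good} otherwise. We have $\nu(U_s)\leq2rD\leq\eta$. By Markov's inequality and the bound $r\geq4/\eta$, we also have $\nu(V)\leq16D\leq\eta$.

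Choose $z$ according to $\nu$, independently of the random polygon. We claim that
\begin{align}
\PP(\text{edges $1$ and $j$ are broken})&\leq2\eta D&&(3\leq j\leq3n-1),\label{equation:ee}\\
\PP(\text{$\gamma(0)$ is bad and edge $j$ is broken})&\leq17\eta D&&(2\leq j\leq3n-1),\label{equation:ve}\\
\PP(\text{$\gamma(0)$ and $\gamma(1)$ are bad})&\leq32\eta D.\label{equation:vv}
\end{align}
These events say that $z$ lies in $U_{s_1}\cap\gamma(j-1)U_{s_j}$, in $V\cap\gamma(j-1)U_{s_j}$, and in $V\cap\gamma(1)V$, respectively. Take the index $i$ given by Lemma \ref{lemma:polygon}, using $j=2$ for \eqref{equation:vv}, and condition on the two letters other than $s_i$. In each case this fixes both of the sets involved, and only the translating element remains random. Apply Lemma \ref{lemma:sparse}, and then average over the two fixed letters.

\paragraph{Moving the bad vertices.} For $z\notin V$, put $\ell(z):=1$. For $z\in V$, let $\ell(z)$ be an element $t\in\genset$ minimizing $|\{s\in\genset:t\not\sim_zs\}|$, with ties resolved by a fixed ordering of $\genset$. Define $b(z):=f_z(\ell(z))$, which equals $1_H$ off $V$. By \eqref{equation:f},
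$$c(g^{-1},z)^{-1}c''(g^{-1},z)=f_z\big(g\,\ell(g^{-1}z)\big)\,f_z(\ell(z))^{-1}.$$
Hence $D(c,c'')$ is the probability of the event
$$E:=\{\ell(z)\not\sim_zs_1\ell(s_1^{-1}z)\}.$$
We divide $E$ according to which of the vertices $1$ and $s_1$ are bad.

\paragraph{Both vertices good.} Here $E$ says that edge $1$ is broken. Since the polygon is closed and $\sim_z$ is transitive, some other edge is also broken. Given $z$ and $s_1$, edge $2$ is a uniformly random edge at the good vertex $s_1$, and edge $3n$ is a uniformly random edge at the good vertex $1$. So each of these is broken with conditional probability at most $1/16$. The remaining edges are covered by \eqref{equation:ee}. This part of $E$ therefore has probability at most $D/8+6n\eta D$.

\paragraph{Exactly one vertex bad.} If $1$ is bad and $s_1$ is good, then $E$ says that $\ell(z)\not\sim_zs_1$. The element $s_3^{-1}$ is uniform in $\genset$ and independent of $(z,s_1)$, so the choice of $\ell(z)$ gives
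$$\PP(z\in V\text{ and }\ell(z)\not\sim_zs_1)\leq\PP(z\in V\text{ and }s_3^{-1}\not\sim_zs_1).$$
Edges $2,\ldots,3n-1$ form a detour from $s_1$ to $s_3^{-1}$, and on the last event one of them is broken. By \eqref{equation:ve}, the probability is at most $51n\eta D$. The case where $1$ is good and $s_1$ is bad is carried to this one by the measure preserving map $(z,s_1)\mapsto(s_1^{-1}z,s_1^{-1})$, so it obeys the same bound.

\paragraph{Both vertices bad.} By \eqref{equation:vv}, this has probability at most $32\eta D$. Adding the cases, we obtain
$$D(c,c'')\leq\frac D8+(108n+32)\eta D\leq\frac D2.\qedhere$$
\end{proof}

\begin{proposition}
\label{proposition:local}
If $D(c,c')\leq\eta/(2r)$, then $c$ and $c'$ are cohomologous.
\end{proposition}

\begin{proof}
Let $c_0:=c'$. Repeated use of Lemma \ref{lemma:halving} gives functions $b_k$ and cocycles $c_{k+1}(g,z)=b_k(gz)c_k(g,z)b_k(z)^{-1}$ with
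$$D(c,c_k)\leq2^{-k}D(c,c')\qquad\text{and}\qquad\nu\{b_k\neq1_H\}\leq16\cdot2^{-k}D(c,c').$$
By the Borel--Cantelli lemma, for almost every $z$ the product $b_k(z)\cdots b_0(z)$ is eventually constant; call its final value $b(z)$. Then $c_k$ converges almost everywhere to $c_\infty(g,z):=b(gz)c'(g,z)b(z)^{-1}$, so $D(c,c_\infty)=0$. Cocycles which agree on a generating set are equal, and thus $c=c_\infty$.
\end{proof}

\section{Proof of the main theorem.}
\label{section:main}

With Proposition \ref{proposition:local} in hand, we follow the scheme of \cite{popa07,furman}. We use Popa's untwisting lemma (\cite[Theorem 3.1]{popa07}, \cite[Theorem 3.4]{furman}) in the following form, which is \cite[Lemma 1.1]{btd} over a one point base.

\begin{lemma}
\label{lemma:untwist}
Let a countable group act on probability spaces $X_0$ and $X_1$, preserving the measures, and suppose that the action on $X_1$ is weakly mixing. Let $c_0$ and $c_1$ be cocycles over $X_0$ and $X_1$ with values in the same countable group. If their pullbacks to $X_0\times X_1$ are cohomologous, then $c_0$ is cohomologous to a homomorphism.
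\end{lemma}

\begin{proposition}
\label{proposition:largerank}
$\Gamma$ has Bernoulli cocycle rigidity.
\end{proposition}

\begin{proof}
Let $c:\Gamma\times A^\Gamma\to H$ be a cocycle, and let $Z:=(A\times A\times[0,1])^\Gamma$. For $z=(x,x',\omega)\in Z$ and $t\in[0,1]$, define $x_t\in A^\Gamma$ by taking $x_t(g):=x'(g)$ if $\omega(g)<t$ and $x_t(g):=x(g)$ otherwise. The map $z\mapsto x_t$ is equivariant and measure preserving, so $c_t(g,z):=c(g,x_t)$ is a cocycle over $Z$.

Let $\delta>0$. There is a finite set $F\subseteq\Gamma$ such that, for each $s\in\genset$, the function $c(s,x)$ agrees with a function of $x|_F$ outside a set of measure $\delta$. The probability that $x_t|_F\neq x_{t'}|_F$ is at most $|F|\,|t-t'|$, so
$$D(c_t,c_{t'})\leq2\delta+|F|\,|t-t'|.$$
Taking $\delta$ small and then $q$ large, we see from Proposition \ref{proposition:local} that $c_{j/q}$ is cohomologous to $c_{(j+1)/q}$ for $0\leq j<q$. Hence $c_0(g,z)=c(g,x)$ is cohomologous to $c_1(g,z)=c(g,x')$. Now apply Lemma \ref{lemma:untwist} with $X_0=A^\Gamma$ and $X_1=(A\times[0,1])^\Gamma$.
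\end{proof}

To pass from $\Gamma$ to larger groups, we need a standard consequence of mixing.

\begin{lemma}
\label{lemma:constant}
Let $K$ be an infinite subgroup of a countable group $G$, and let $\phi,\psi:K\to H$ be functions. If $b:A^G\to H$ is measurable and $b(kx)=\phi(k)b(x)\psi(k)^{-1}$ almost everywhere for all $k\in K$, then $b$ is almost everywhere constant.
\end{lemma}

\begin{proof}
The set $\{(x,x'):b(x)=b(x')\}$ is $K$-invariant, and has positive measure because $H$ is countable. Since $K$ acts ergodically on $A^G\times A^G$, this set is conull.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:mainintro}]
The second assertion is Proposition \ref{proposition:largerank}, because Definition \ref{definition:r} allows every sufficiently large $r$. For the first, let $G=B(m,n)$, take $N$, $\Lambda$ and $\Gamma_k$ from Lemma \ref{lemma:lifts}, and let $c:G\times A^G\to H$ be a cocycle. The restriction of $A^G$ to a subgroup is a Bernoulli shift of that subgroup. So, by Proposition \ref{proposition:largerank}, the restriction of $c$ to each $\Gamma_k$ is cohomologous to a homomorphism. After replacing $c$ by a cohomologous cocycle, we may assume that the subgroup
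$$C:=\{g\in G:c(g,\cdot)\text{ is almost everywhere constant}\}$$
contains $\Gamma_1=\langle y_1,\ldots,y_r\rangle$. For $g\in C$, write $c(g)$ for the constant value.

\paragraph{Showing that $C$ contains $N$.} Let $k\in N$. There are a function $b$ and a homomorphism $\phi$ with $c(g,x)=b(gx)\phi(g)b(x)^{-1}$ for $g\in\Gamma_k$. For $g$ in the infinite group $\Lambda\subseteq\Gamma_1\cap\Gamma_k$, this reads $b(gx)=c(g)b(x)\phi(g)^{-1}$. By Lemma \ref{lemma:constant}, $b$ is constant. Therefore $\Gamma_k\subseteq C$, and $k=(ky_1)y_1^{-1}\in C$.

\paragraph{Showing that $C=G$.} Let $g\in G$. For $k\in N$, expanding $c(gk,x)$ in two ways gives
$$c(g,kx)=c(gkg^{-1})\,c(g,x)\,c(k)^{-1}.$$
As $N$ is infinite, Lemma \ref{lemma:constant} shows that $g\in C$. Thus $c$ is a homomorphism.
\end{proof}

The deduction of Theorem \ref{theorem:oe} is due to Popa \cite{popa07}; we include it for completeness.

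\begin{proof}[Proof of Theorem \ref{theorem:oe}]
Let $G=B(m,n)$, and let $\theta:A^G\to Y$ be an orbit equivalence onto an essentially free action of $H$. The equation $\theta(gx)=c(g,x)\theta(x)$ defines a cocycle, and Theorem \ref{theorem:mainintro} lets us write $c(g,x)=b(gx)\phi(g)b(x)^{-1}$. The map $\theta'(x):=b(x)^{-1}\theta(x)$ satisfies $\theta'(gx)=\phi(g)\theta'(x)$, and it is injective and measure preserving on each level set of $b$.

Since $G$ acts essentially freely, the translates of such a level set by $\ker\phi$ are pairwise disjoint. Hence $\ker\phi$ is a finite normal subgroup of $G$, and so it is trivial. If $\theta'(x')=h\theta'(x)$ with $h\in H$, then $x'=gx$ for some $g\in G$, and freeness gives $h=\phi(g)$. Taking $h=1_H$, we see that $\theta'$ is injective, and therefore an isomorphism of probability spaces. Taking $h$ arbitrary, we then see that $\phi$ is onto.
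\end{proof}

\section{Crossed products.}
\label{section:factors}

We now use the same polygons to prove an operator version of Proposition \ref{proposition:local}. Broken edges are replaced by the large part of the spectrum of an operator. Put $\varepsilon:=\eta^2/(3n)$.

\begin{proposition}
\label{proposition:operator}
Let $(\tM,\tau)$ be a tracial von Neumann algebra, and let $u,v$ be homomorphisms from $\Gamma$ to its unitary group. Suppose that the representation $\xi\mapsto u_g\xi u_g^*$ on $L^2(\tM)\ominus\CC$ is weakly contained in $\lambda$, and that $\|u_s-v_s\|_2\leq\varepsilon$ for all $s\in\genset$. Then there is $w\in L^2(\tM)$ with $\|w-1\|_2\leq\varepsilon$ and $v_gw=wu_g$ for all $g\in\Gamma$.
\end{proposition}

\begin{proof}
Define a unitary representation of $\Gamma$ on $L^2(\tM)$ by $\pi(g)\xi:=v_g\xi u_g^*$.

\paragraph{Estimating the far edges.} Let $h$ be a random element of word length at most $3n$ with $\|\EE\lambda(h)\|\leq\eta$. We claim that for all $\xi,\zeta\in L^2(\tM)$,
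\begin{equation}
\label{equation:far}
|\EE\langle\pi(h)\xi,\zeta\rangle|\leq|\tau(\xi)|\,|\tau(\zeta)|+(\sqrt{2\eta}+3\eta)\|\xi\|_2\|\zeta\|_2.
\end{equation}
We may assume that $\xi$ and $\zeta$ are unit vectors. Write $\xi=\xi_0+\xi_1$, where $\xi_0:=\xi\,1_{[0,1/\eta]}(|\xi|)$. Then $\|\xi_0\|_\infty\leq1/\eta$ and $\|\xi_1\|_1\leq\eta$. For the bounded part we have
$$\|\pi(h)\xi_0-u_h\xi_0u_h^*\|_2\leq\frac{3n\varepsilon}\eta=\eta,\qquad\|\EE\,u_h\xi_0u_h^*-\tau(\xi_0)\|_2\leq\eta,\qquad|\tau(\xi_0)-\tau(\xi)|\leq\eta,$$
the middle bound coming from weak containment. So $|\EE\langle\pi(h)\xi_0,\zeta\rangle|\leq|\tau(\xi)|\,|\tau(\zeta)|+3\eta$. For the other part, polar decomposition and H\"older's inequality with exponents $4,2,4$ give
$$|\langle\pi(h)\xi_1,\zeta\rangle|\leq\big\||\xi_1|u_h^*|\zeta|\big\|_1\leq\big\||\xi_1|^{1/2}u_h^*|\zeta|^{1/2}\big\|_2=\tau\big(u_h|\xi_1|u_h^*|\zeta|\big)^{1/2}.$$
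By weak containment again, the expectation of the last trace is at most $\|\xi_1\|_1\|\zeta\|_1+\eta\leq2\eta$. This proves \eqref{equation:far}.

\paragraph{Going around the polygon.} Let $T:=1-\EE\pi(s_1)$, a positive operator. Fix $\xi\in L^2(\tM)$, and put $\beta(s):=\pi(s)\xi-\xi$ and $I:=\EE\|\beta(s_1)\|_2^2=2\langle T\xi,\xi\rangle$. Since $s^n=1$, we have $\sum_{k=0}^{n-1}\pi(s^k)\beta(s)=0$. Pairing this with the vector $1$ and using $\|\pi(s^{-k})1-1\|_2\leq n\varepsilon$, we get
\begin{equation}
\label{equation:trace}
|\tau(\beta(s))|\leq n\varepsilon\|\beta(s)\|_2\leq\sqrt\eta\,\|\beta(s)\|_2\qquad(s\in\genset).
\end{equation}
The polygon is closed, so $\sum_{j=1}^{3n}\pi(\gamma(j-1))\beta(s_j)=0$, and therefore
$$\sum_{j=1}^{3n}\EE\big\langle\pi(\gamma(j-1))\beta(s_j),\beta(s_1)\big\rangle=0.$$
The term $j=1$ equals $I$. The terms $j=2$ and $j=3n$ each equal $-\|T\xi\|_2^2$, by independence and the identity $\pi(s^{-1})\beta(s)=-\beta(s^{-1})$. For every other $j$, condition as in Lemma \ref{lemma:polygon}, which fixes $s_1$ and $s_j$. Then \eqref{equation:far}, \eqref{equation:trace} and the Cauchy--Schwarz inequality bound the absolute value of the term by $(\sqrt{2\eta}+4\eta)I$. Because $3n(\sqrt{2\eta}+4\eta)\leq1/2$, we conclude that $I\leq4\|T\xi\|_2^2$.

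Thus $T\leq2T^2$, so the spectrum of $T$ misses $(0,1/2)$. Let $w$ be the orthogonal projection of $1$ onto $\ker T$. Then $w$ is $\pi$-invariant, and $\|w-1\|_2^2\leq2\langle T1,1\rangle\leq\varepsilon^2$.
\end{proof}

Let $G'$ and $X'$ be as in Theorem \ref{theorem:factors}, let $M=L^\infty(X')\rtimes G'$, and let $L(G')\subseteq M$ be the group factor. We will use the following published results.
\begin{enumerate}
\item[(a)] (\cite{ioana07}, \cite[Lemma 5]{ci}; see \cite[\S4]{ipv}.) Ioana's tensor length deformation consists of a tracial von Neumann algebra $\tM\supseteq M$ and trace preserving automorphisms $\alpha_t$ of $\tM$, with $\|\alpha_t(a)-a\|_2\to0$ as $t\to0$ for each $a$. The $M$-bimodule $L^2(\tM)\ominus L^2(M)$ is weakly contained in the coarse bimodule $L^2(M)\otimes L^2(M)$.
\item[(b)] (A special case of \cite[Theorem 4.2]{ipv}.) Let $Q\subseteq M$ be a II$_1$ subfactor with $Q'\cap M=\CC$. If there is $t\in(0,1)$ such that $\|\alpha_t(a)-a\|_2\leq1$ for all unitaries $a\in Q$, then a unitary of $M$ conjugates $Q$ into $L(G')$.
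\item[(c)] (\cite[Theorem 3.1]{popa06a}.) If a unitary of $M$ conjugates some diffuse von Neumann subalgebra of $L(G')$ into $L(G')$, then it belongs to $L(G')$.
\item[(d)] (Popa's conjugacy criterion \cite[Theorems 0.7 and 5.2]{popa06b}.) If also $M=L^\infty(X)\rtimes G$ for a free mixing action, and $L(G)\subseteq L(G')$, then the two actions are conjugate.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{theorem:factors}]
Identify $L^\infty(X)\rtimes G$ with $M$, and let $(u_g)_{g\in G}$ be its canonical unitaries. Conjugation by these unitaries on $L^2(M)=L^2(X)\otimes\ell^2(G)$ is the tensor product of the Koopman representation and the conjugation representation. Each factor is the sum of a one dimensional trivial representation and a subrepresentation of a multiple of $\lambda$; for the second factor, this holds because centralizers in $G$ are finite. So the representation on $L^2(M)\ominus\CC$ is contained in a multiple of $\lambda$. Conjugation on the coarse bimodule is also a multiple of $\lambda$. By (a), conjugation on $L^2(\tM)\ominus\CC$ is therefore weakly contained in $\lambda$. Both statements pass to subgroups of $G$.

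Take $N$, $\Lambda$ and $\Gamma_k$ from Lemma \ref{lemma:lifts}, and fix $k\in N$. By the previous paragraph, $L(\Gamma_k)'\cap M=\CC$. For small $t>0$, Proposition \ref{proposition:operator} applies to $\Gamma_k\cong\Gamma$ with $v_g:=\alpha_t(u_g)$. By linearity and normality, the resulting vector satisfies $\alpha_t(a)w=wa$ for all $a\in L(\Gamma_k)$. Hence $\|\alpha_t(a)-a\|_2\leq2\varepsilon$ for all unitaries $a\in L(\Gamma_k)$. By (b), there is a unitary $w_k\in M$ with $w_kL(\Gamma_k)w_k^*\subseteq L(G')$.

After changing our identification by an inner automorphism, we may assume that $L(\Gamma_1)\subseteq L(G')$. Each $w_k$ then conjugates the diffuse algebra $L(\Lambda)\subseteq L(G')$ into $L(G')$, so $w_k\in L(G')$ by (c). It follows that $L(\Gamma_k)\subseteq L(G')$ for all $k\in N$, and thus $L(N)\subseteq L(G')$. Every $u_g$ normalizes the diffuse algebra $L(N)$, so (c) gives $L(G)\subseteq L(G')$. By (d), the actions are conjugate.
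\end{proof}

\end{document}
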